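\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\newcommand\real{\mathbb R}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dv{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\dup{\,\mathrm d}
\newcommand\nn{\mathbf n}
\allowdisplaybreaks

\begin{document}

\title{Simplicity Of The First Eigenvalue Of\\
The Biharmonic Operator On A Convex Region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first eigenvalue of the clamped plate is simple on every
bounded convex region in the plane, although the groundstate may change sign
infinitely often. We find an explicit lower bound on the spectral gap, which
has the correct order for long rectangles. The groundstate satisfies a sharp
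inequality of Payne--Rayner type, with equality only for the disk, and it has
the sign of its mean at the centre of any largest inscribed disk. These results
follow from a Rellich identity built from the points where such a disk touches
the boundary.
\end{abstract}

\section{Introduction}

The groundstate of the Dirichlet Laplacian is positive and unique, and much
work has gone into deciding how far this remains true for the biharmonic
operator. In this paper we consider the clamped plate problem
\begin{equation}\label{eqn:eprob}
  \Delta^2f=\mu f\text{ in }\Omega,\qquad
  f=\frac{\partial f}{\partial\nn}=0\text{ on }\partial\Omega,
\end{equation}
where $\Omega\subseteq\real^2$ is bounded, open and convex. For the disk both
properties follow from the positivity of Boggio's Green's
function~\cite{Bogg}, and this argument extends to regions close to a
disk~\cite{GGS}. In general both properties fail. The first eigenvalue of an
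annulus with a small hole is double~\cite{CDS}, and the computations of Brown,
Davies, Jimack and Mihajlovi\'c~\cite{BDJM} show the two lowest eigenvalues of
a dumb-bell crossing more than once as its neck is narrowed. See~\cite{Swee}
for a survey.

Convexity does not restore positivity. Coffman~\cite{Coff}, and Kozlov,
Kondrat'ev and Maz'ya~\cite{KKM}, showed that infinitely many changes of sign
occur near a right angle, so the Perron--Frobenius argument is unavailable even
for the square. Simplicity is known for generic regions~\cite{OZ}, and for
sufficiently regular minimisers of the first eigenvalue at given
area~\cite{Leyl}. On rectangles, Owen~\cite{Owen} used approximate separation
of variables to bound the low eigenvalues, and deduced from the resulting gap
that the negative part of the groundstate is small. Buoso and
Freitas~\cite{BF} remark that even for the square the results on simplicity are
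of a numerical nature. We know of no earlier result which applies to all convex
regions.

The operator in~\eqref{eqn:eprob} is the one associated with the form
\[ Q(f)=\int_\Omega|\Delta f|^2,\qquad f\in W_0^{2,2}(\Omega). \]
We write $\mu_1\leq\mu_2\leq\dots$ for its eigenvalues, repeated according to
multiplicity, and $f_n$ for corresponding real orthonormal eigenfunctions. Let
$\lambda$ be the first eigenvalue of the Dirichlet Laplacian on $\Omega$, let
$x_0$ be the centre of a largest disk contained in $\Omega$, and put
$R=\sup_{x\in\Omega}|x-x_0|$, so that $R\leq\operatorname{diam}\Omega$. Our
main result (theorem~\ref{thm:gap}) is that for every bounded convex $\Omega$
\begin{equation}\label{eqn:gap}
  \mu_2-\mu_1\geq\frac{2\pi\lambda}{R^2}.
\end{equation}
In particular \emph{the first eigenvalue is always simple}. This is a fourth
order counterpart of the gap estimates of~\cite{SWYY,AC}, whose proofs depend
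upon the positivity and log-concavity of the groundstate.

We also obtain information about the sign of $f_1$. In theorem~\ref{thm:pr} we
prove that
\begin{equation}\label{eqn:pr}
  \mu_1\Big(\int_\Omega f_1\Big)^2\geq8\pi\int_\Omega|\nabla f_1|^2,
\end{equation}
with equality if and only if $\Omega$ is a disk. This should be compared with
the inequality $\lambda(\int g)^2\geq4\pi\int g^2$ of Payne and
Rayner~\cite{PR} for the groundstate $g$ of the membrane. It follows that $f_1$
has every symmetry of $\Omega$, and that its sign may be fixed by requiring
$\int f_1>0$. With this choice (theorem~\ref{thm:centre})
\begin{equation}\label{eqn:centre}
  f_1(x_0)\geq\frac1{R^2}\Big(\frac{2\pi\lambda}{\mu_1}\Big)^{1/2}.
\end{equation}
For centrally symmetric convex regions we prove simplicity, and an analogue
of~\eqref{eqn:pr}, for every power of the Laplacian
(theorem~\ref{thm:poly}).

Our method is to write a function $w$ in the form $(x-x_0)\cdot V$ and to use
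$\dv V$ as a multiplier. In the resulting identity some terms have a sign
because $\Omega$ is convex, and others because $Q-\mu_1$ is non-negative on
test functions constructed from $V$. Multiplier identities go back to
Rellich~\cite{Rell}, and Djitte, Fall and Weth~\cite{DFW} have used one to show
that the radial eigenvalues of the fractional Laplacian are simple. The main
new ingredient is the choice of $V$. It is determined by the points of contact
of the inscribed disk, through the sum of cotangents familiar from Loewner's
equation with several slits.

No computer assistance is needed. The method is however two-dimensional, and we
do not expect the constant in~\eqref{eqn:gap} to be optimal.

\section{A Vector Field Associated with the Inscribed Disk}\label{sec:field}

After a translation and a dilation we may assume that the unit disk $D$ is a
largest disk in $\Omega$, and that $x_0=0$. We identify $\real^2$ with
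$\mathbb C$ and write $x=\rho\zeta$, $\zeta=e^{i\theta}$,
$X\cdot Y=\re\overline XY$ and $X\wedge Y=\im\overline XY$. Functions on
$\Omega$ are extended by zero. A function in $W^{2,2}(\real^2)$ which vanishes
outside $\Omega$ lies in $W_0^{2,2}(\Omega)$, as one sees by dilating and
mollifying it.

We call a convex region containing $D$ \emph{admissible} if its boundary is
$C^\infty$ and coincides with $\partial D$ near three distinct points
$\nu_j=e^{i\theta_j}$ for which
\begin{equation}\label{eqn:john}
  \sum\alpha_j\nu_j=0,\qquad\sum\alpha_j=1,\qquad\alpha_j>0.
\end{equation}
These points divide $\partial D$ into arcs of length less than $\pi$.

\begin{lemma}\label{thm:approx}
There are admissible regions $\Omega_k$ such that
\begin{equation}\label{eqn:approx}
  (1-\epsilon_k)\Omega\subseteq\Omega_k\subseteq(1+\epsilon_k)\Omega,\qquad
  \epsilon_k\rightarrow0.
\end{equation}
For any convex regions satisfying~\eqref{eqn:approx} the quantities $\mu_n$,
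$\lambda$ and $R$ converge to those of $\Omega$. If
$g_k\in W_0^{2,2}(\Omega_k)$ and $Q(g_k)$ is bounded, then a subsequence
converges weakly in $W^{2,2}$, strongly in $W^{1,2}$ and uniformly to an
element of $W_0^{2,2}(\Omega)$. If the $g_k$ are normalised groundstates then
so is the limit.
\end{lemma}

\begin{proof}
The origin lies in the convex hull of $\partial D\cap\partial\Omega$, for
otherwise $D$ could be moved and enlarged. It therefore lies in the convex hull
of a set $S$ of at most three contact points. Let $I_\delta$ be the set of unit
vectors within an angle $\delta$ of $S$, and let $g(\theta)$ be the support
function of
\[ K=\{x\in\overline\Omega:x\cdot\nu\leq1\text{ for all }\nu\in I_\delta\}. \]
The set $K$ contains $D$ and $(1+\delta R)^{-1}\Omega$, and $g=1$ on
$I_\delta$. Put $g_\delta=(1-\delta)g*\eta+\delta$, where $\eta\geq0$ is a
mollifier supported in $(-\delta/2,\delta/2)$. Then $g_\delta\geq1$ and
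$g_\delta+g_\delta''\geq\delta$, so $g_\delta$ is the support function of a
smooth convex region containing $D$. The boundary of this region contains
$I_{\delta/2}$, in the interior of which we can choose points
satisfying~\eqref{eqn:john}. As $\delta\rightarrow0$, $g_\delta$ converges
uniformly to the support function of $\Omega$. This gives~\eqref{eqn:approx}.
The other statements follow from domain monotonicity, scaling, compactness of
the Sobolev embeddings and the weak lower semicontinuity of $Q$.
\end{proof}

Until the end of section~\ref{sec:rellich} we assume that $\Omega$ is
admissible. After a rotation $\nu_1\nu_2\nu_3=-1$, and then
\[ p(\zeta):=\prod(1-\overline\nu_j\zeta)=1+a\zeta+\overline a\zeta^2+\zeta^3,
   \qquad a=-\sum\overline\nu_j. \]
Note that $\zeta^{-3/2}p(\zeta)$ is real when $|\zeta|=1$. Off the three rays
$\theta=\theta_j$ define
\[ M(x)=\frac{2\zeta(1+a\zeta)}{\rho\,p(\zeta)}. \]

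Let $\mathcal D$ be the space of real $w\in C^\infty(\overline\Omega)$ such
that $w$ and $\nabla w$ vanish on $\partial\Omega$. By elliptic regularity it
contains every $f_n$. Given $w\in\mathcal D$, define $\phi(\rho)\in\real$ and
$\psi(\rho)\in\real^2$ by
\[ \phi(\rho)+\rho\,\nu_j\cdot\psi(\rho)=w(\rho\nu_j),\qquad j=1,2,3. \]
Both are zero for $\rho\geq1$, and $\tilde w=w-\phi-x\cdot\psi$ vanishes on the
three rays. For $x\neq0$ put
\begin{gather*}
  Z=\frac{2\zeta^2\tilde w}{\rho\,p(\zeta)},\qquad
  U=\psi+M\tilde w,\qquad V=U+\frac{\phi\,x}{\rho^2},\qquad u=Tw=\dv V.
\end{gather*}
The map $T$ is linear. Since $\zeta^{-1/2}Z$ is real we have
\begin{equation}\label{eqn:real}
  \overline Z=\overline\zeta Z,\qquad U=\psi+\overline Z+aZ.
\end{equation}
We expand $Z=\sum_{n\in\mathbb Z}Z_n(\rho)\zeta^n$. For a complex function $X$
we write $X_\theta=\partial X/\partial\theta$ and
\[ \sigma(X)=|X|^2-X\wedge X_\theta. \]
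The symbol $\oint$ denotes the integral with respect to $\theta$ over the part
of the circle $|x|=\rho$ lying in $\Omega$. Derivatives in integrands are taken
pointwise.

\begin{theorem}\label{thm:field}
\begin{enumerate}
\item[(i)] We have $|a|<1$ and $x\cdot M=1$, so that $x\cdot V=w$. At points of
$\partial\Omega\setminus\partial D$ the outward normal $\nn$ satisfies
$M\cdot\nn>0$;
\item[(ii)] The functions $U$, $V$ and $Z$ vanish outside $\Omega$ and lie in
$W^{2,\infty}_{\mathrm{loc}}(\real^2\setminus\{0\})$. On
$\Omega\setminus\overline D$ they are restrictions of functions in
$C^\infty(\real^2)$. On $D$ each of
\[ U,\qquad V-w(0)x/\rho^2,\qquad Z-Z_0 \]
is an affine function plus $\rho^2$ times a function of $(\rho,\theta)$ which
is smooth for $0\leq\rho\leq1$, and $Z_0/\rho$ is smooth on $[0,1]$. In
particular $U\in W_0^{2,2}(\Omega)$, and $u$ is Lipschitz and vanishes on
$\partial\Omega$;
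\item[(iii)] For $\rho\neq1$,
\[ \oint\sigma(V)=\oint\big\{|U|^2+(1-|a|^2)Z\wedge Z_\theta\big\}, \]
and the same holds with $\Delta V$, $\Delta U$, $\Delta Z$ in place of $V$,
$U$, $Z$;
\item[(iv)] We have $\int u=-2\pi w(0)$ and
\begin{gather}
  -2\int wu=2\pi w(0)^2+\int\sigma(V)\geq\|U\|_2^2,\label{eqn:l2}\\
  \|u\|_2\geq\pi R^{-2}\|w\|_2.\label{eqn:inj}
\end{gather}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of theorem~\ref{thm:field} (i)]
For complex $\zeta$,
\begin{equation}\label{eqn:partial}
  \sum\frac{\alpha_j}{1-\overline\nu_j\zeta}=\frac{1+a\zeta}{p(\zeta)},
\end{equation}
because by~\eqref{eqn:john} the left hand side is $O(\zeta^{-2})$ at infinity
and $1+O(\zeta^2)$ at zero. It has a pole at each $\nu_j$, and real part at
least $1/2$ elsewhere in the closed unit disk. So $1+a\zeta$ has no zero in
that disk, and $|a|<1$. On the unit circle~\eqref{eqn:partial} gives
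\[ M=\frac\zeta\rho\Big(1+i\sum\alpha_j\cot\frac{\theta-\theta_j}2\Big), \]
whence $x\cdot M=1$.

Let $\theta_1<\theta_2$ be consecutive contact angles. By the last formula the
branch of $\arg M$ lying within $\pi/2$ of $\theta$ tends to $\theta_1+\pi/2$
as $\theta\downarrow\theta_1$, and to $\theta_2-\pi/2$ as
$\theta\uparrow\theta_2$. Since $M$ is a real multiple of
$\zeta^{-1/2}(1+a\zeta)$,
\[ \frac{\partial\arg M}{\partial\theta}
   =-\frac12+\re\frac{a\zeta}{1+a\zeta}<0. \]
Hence $\theta_2-\pi/2<\arg M<\theta_1+\pi/2$ in the sector
$\theta_1<\theta<\theta_2$. By convexity $\theta_1\leq\arg\nn\leq\theta_2$ on
the part of $\partial\Omega$ in this sector, so $M\cdot\nn>0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:field} (ii)]
On $\overline D$ the function $\tilde w$ is smooth in $(\rho,\theta)$ and
vanishes at the simple zeros of $p$, so $\tilde w/p$ is also smooth in
$(\rho,\theta)$. Outside $D$ we have $\tilde w=w$, and the closure of
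$\Omega\setminus\overline D$ does not meet the three rays. Away from the origin
$w$, $\phi$ and $\psi$ are $C^1$ with bounded second derivatives, and so the
same is true of $Z$ away from the rays. In a thin sector about a ray,
$\tilde w$ has a double zero on the unit circle and vanishes beyond it, and
hence so does $Z$.

It remains to examine the origin. The construction on $D$ is linear in $w|_D$,
so we may treat the parts of the Taylor expansion of $w$ separately. The affine
part gives $\phi=w(0)$, $\psi=\nabla w(0)$ and $Z=0$. The remainder after the
quadratic terms is $\rho^3$ times a smooth function of $(\rho,\theta)$. It
contributes $\rho^2$ times such a function to each of $\phi x/\rho^2$, $\psi$
and $Z$.

Finally let $w$ be a homogeneous quadratic. Then $\phi/\rho^2$ and $\psi/\rho$
are constant, and $\zeta^2\tilde w/\rho^2$ is a polynomial in $\zeta$ of degree
at most four which is divisible by $p$. So $Z=\gamma_0\rho+\gamma_1x$ for
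certain constants, and $U$ is a real linear map plus $\gamma_2\rho$. Since
$x\cdot U=w-\phi$ is an even function of $x$, we have $\gamma_2=0$.

The statement about $u$ follows because $x/\rho^2$ has zero divergence away
from the origin.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:field} (iii)]
For every complex function $X$,
\[ (\overline X+aX)\wedge(\overline X+aX)_\theta=-(1-|a|^2)X\wedge X_\theta. \]
For $\rho>1$ we have $V=U=\overline Z+aZ$, and the result follows. For $\rho<1$
all the functions are smooth on the whole circle, and if $X=\sum X_n\zeta^n$
then
\[ \oint\sigma(X)=2\pi\sum(1-n)|X_n|^2,\qquad
   \oint X\wedge X_\theta=2\pi\sum n|X_n|^2. \]
The difference $V-U$ contains only the mode $n=1$, which does not affect the
first sum. The function $\psi$ contains only the mode $n=0$, which does not
affect the second. So the result again follows from~\eqref{eqn:real}. The same
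argument applies to the Laplacians.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:field} (iv)]
The flux of $V$ through a small circle about the origin tends to $2\pi w(0)$,
which gives the first statement. For any plane vector field $X$, direct
differentiation shows that
$X\cdot\nabla(x\cdot X)=(x\cdot X)\dv X+\sigma(X)$. Therefore
\begin{equation}\label{eqn:div}
  \dv\big((x\cdot X)X\big)=2(x\cdot X)\dv X+\sigma(X)
  =2X\cdot\nabla(x\cdot X)-\sigma(X).
\end{equation}
Taking $X=V$ and integrating against a smooth function $\omega(\rho)$ we obtain
\[ -2\int\omega wu=2\pi\omega(0)w(0)^2+\int\frac{\omega'}\rho w^2
   +\int\omega\,\sigma(V). \]
Since $\zeta^{-1/2}Z$ is real, $Z\wedge Z_\theta=|Z|^2/2$. So
$\oint\sigma(V)\geq\oint|U|^2$ by part (iii), and $\omega=1$
gives~\eqref{eqn:l2}. Now let $0<\kappa<\pi R^{-2}$ and
$\omega=\tan(\kappa\rho^2/2)$, so that $\omega'/\rho=\kappa(1+\omega^2)$. Then
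\[ 0\leq\int(u+\kappa\omega w)^2
   \leq\int\Big\{u^2-\kappa\frac{\omega'}\rho w^2+\kappa^2\omega^2w^2\Big\}
   =\|u\|_2^2-\kappa^2\|w\|_2^2, \]
and~\eqref{eqn:inj} follows.
\end{proof}

\section{A Rellich Identity}\label{sec:rellich}

In this section $\mu=\mu_1$ and $Q_\mu(g)=Q(g)-\mu\|g\|_2^2$. Thus
$Q_\mu(g)\geq0$ for all real or complex $g\in W_0^{2,2}(\Omega)$. The test
function $(1-\rho^2)^2$ on $D$ shows that
\begin{equation}\label{eqn:mu}
  \mu\leq320/3.
\end{equation}

\begin{theorem}\label{thm:rellich}
Let $w\in\mathcal D$ and $u=Tw$. Then
\begin{equation}\label{eqn:rellich}
  2\pi\mu\,w(0)^2=2\int_\Omega u(\Delta^2w-\mu w)+4\|\nabla u\|_2^2
  +Q_\mu(U)+B+(1-|a|^2)J,
\end{equation}
where
\[ B=\int_{\partial\Omega}(x\cdot\Delta V)(\nn\cdot\Delta V),\qquad
   J=\int_\Omega\big\{\Delta Z\wedge(\Delta Z)_\theta
   -\mu Z\wedge Z_\theta\big\}, \]
the boundary values being taken from within $\Omega$. Each of the last three
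terms in~\eqref{eqn:rellich} is non-negative.
\end{theorem}

\begin{proof}
Put $Y=\Delta V$ on $\Omega\setminus\{0\}$. The field $x/\rho^2$ is harmonic
and has zero curl away from the origin. So by theorem~\ref{thm:field} (ii), $Y$
is bounded, $\nabla Y=O(\rho^{-1})$ off the unit circle, and
\[ Y=\nabla u+\nabla^\perp\curl V, \]
where $\curl V$ is Lipschitz and vanishes on $\partial\Omega$. Also
$\Delta w=2u+x\cdot Y$, so $x\cdot Y$ is Lipschitz on $\Omega$. Its gradient is
orthogonal in $L^2(\Omega)$ to $\nabla^\perp\curl V$. Hence
\[ -\int_\Omega u\,\Delta^2w=\int_\Omega\nabla u\cdot\nabla\Delta w
   =2\|\nabla u\|_2^2+\int_\Omega Y\cdot\nabla(x\cdot Y). \]
We apply~\eqref{eqn:div} to $Y$ on $D$ and on $\Omega\setminus\overline D$.
Although $Y$ may jump across the unit circle, the normal component of
$(x\cdot Y)Y$ there is $(x\cdot Y)^2$, which is continuous. Thus
\[ -2\int_\Omega u\,\Delta^2w=4\|\nabla u\|_2^2+B+\int_\Omega\sigma(Y). \]
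Subtracting $\mu$ times the equality in~\eqref{eqn:l2}, and using
theorem~\ref{thm:field} (iii), we obtain~\eqref{eqn:rellich}.

Since $U\in W_0^{2,2}(\Omega)$ we have $Q_\mu(U)\geq0$. On
$\partial\Omega\cap\partial D$ we have $\nn=x$, so the integrand of $B$ is a
square. Near any other boundary point $V=Mw$, so $Y=M\Delta w$ at that point
and the integrand is $(\Delta w)^2M\cdot\nn\geq0$. The term $J$ is the subject
of the next lemma.
\end{proof}

\begin{lemma}\label{thm:J}
For every $w\in\mathcal D$ we have $J\geq0$.
\end{lemma}

\begin{proof}
Let $\Delta_\ell=\partial_\rho^2+\rho^{-1}\partial_\rho-\ell^2\rho^{-2}$ and
\[ q_\ell(h)=\int_0^\infty\big(|\Delta_\ell h|^2-\mu|h|^2\big)\rho\dup\rho. \]
By~\eqref{eqn:real}, $Z_{1-n}=\overline{Z_n}$. For $n\geq1$ put $k_n=2n-1$ and
$Z_n(\rho)=\rho F_n(t)$, where $t=\log\rho$. Then
$\rho\Delta_\ell Z_n=F_n''+2F_n'+(1-\ell^2)F_n$. Write
\[ e_n(t)=2|F_n'|^2+\tfrac12(k_n^2-3)|F_n|^2, \]
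which is non-negative for $n\geq2$. For such $n$, $F_n$ and its derivatives are
$O(e^t)$ as $t\rightarrow-\infty$, and integration by parts gives
\begin{gather}
  \int_0^\infty|\Delta_nZ_n|^2\rho\dup\rho=\int_\real\big\{|F_n''|^2
  +2(n^2+1)|F_n'|^2+(n^2-1)^2|F_n|^2\big\}\dup t,\label{eqn:mellin}\\
  q_n(Z_n)-q_{n-1}(Z_n)=k_n\int_\real e_n\dup t.\label{eqn:diff}
\end{gather}
For $n=1$ we find in the same way that
\begin{equation}\label{eqn:diff1}
  \int_1^\infty\big(|\Delta_1Z_1|^2-|\Delta_0Z_1|^2\big)\rho\dup\rho
  =\int_0^\infty e_1\dup t+2\re\overline{Z_1(1)}Z_1'(1).
\end{equation}

\emph{Step 1: a series for $J$.} Since $\Delta Z$ may jump across
$\partial\Omega$, we use difference quotients. Let
$Z^\epsilon(\rho,\theta)=Z(\rho,\theta+\epsilon)$. Parseval's formula on each
circle gives
\begin{multline*}
  \frac1{2\pi}\int_{\real^2}\big\{\Delta Z\wedge\Delta Z^\epsilon
  -\mu Z\wedge Z^\epsilon\big\}\\
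  =q_1(Z_1)\sin\epsilon+\sum_{n\geq2}\big\{q_n(Z_n)\sin n\epsilon
  -q_{n-1}(Z_n)\sin(n-1)\epsilon\big\}.
\end{multline*}
The integrand vanishes unless both $x$ and $e^{i\epsilon}x$ lie in $\Omega$.
Since $X\wedge X^\epsilon=X\wedge(X^\epsilon-X)$, it is then $O(\epsilon/\rho)$
by theorem~\ref{thm:field} (ii). The $n$-th term of the series is at most
\[ \epsilon\big\{n\big(q_n(Z_n)-q_{n-1}(Z_n)\big)+|q_{n-1}(Z_n)|\big\} \]
in modulus. These bounds are summable by~\eqref{eqn:mellin}
and~\eqref{eqn:diff}, because $Z-Z_0\in W^{2,2}(\real^2)$. We may therefore
divide by $\epsilon$ and let $\epsilon\downarrow0$. The result is
\begin{align}
  \frac J\pi&=2q_1(Z_1)+2\sum_{n\geq2}\big\{nq_n(Z_n)
  -(n-1)q_{n-1}(Z_n)\big\}\notag\\
  &=\Sigma+q_1(Z_1)+\sum_{n\geq2}k_n^2\int_\real e_n\dup t,\label{eqn:series}
\end{align}
where
\[ \Sigma=q_1(Z_1)+\sum_{n\geq2}\big\{q_n(Z_n)+q_{n-1}(Z_n)\big\}
   =\sum_{n\neq0}q_{|n|}(Z_n). \]

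\emph{Step 2: a test function.} Define $\tilde h=Z_1$ for $\rho\geq1$ and
\[ \tilde h(\rho)=Z_1(1)-\tfrac12Z_1'(1)(1-\rho^2)\qquad\text{for }\rho<1. \]
Since $Z_0=\overline{Z_1}$, the function $Z-Z_0+\overline{\tilde h}$ agrees
with $Z$ outside $D$. It lies in $W^{2,2}(\real^2)$, and hence in
$W_0^{2,2}(\Omega)$. As $Q_\mu$ is non-negative on it,
\[ \Sigma+q_0(\tilde h)\geq0. \]
By~\eqref{eqn:mu}, \eqref{eqn:diff1} and the elementary lemma~\ref{thm:disk} of
the appendix,
\[ q_1(Z_1)-q_0(\tilde h)\geq\int_0^\infty e_1\dup t-12|F_1(0)|^2. \]
We insert these two inequalities in~\eqref{eqn:series} and discard the
integrals over $t<0$ to obtain
\begin{equation}\label{eqn:outside}
  \frac J\pi\geq\int_0^\infty\sum_{n\geq1}k_n^2e_n\dup t-12|F_1(0)|^2.
\end{equation}

\emph{Step 3: the exterior of the disk.} Fix $t\geq0$ and consider the real
function
\[ G(\theta)=\rho^{-1}e^{-i\theta/2}Z
   =2\re\sum_{n\geq1}F_n(t)e^{ik_n\theta/2}. \]
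It vanishes near each $\theta_j$. On each of the three arcs between these
points, $G'$ has mean zero and both $G$ and $G'$ vanish at the ends. The arcs
are shorter than $\pi$, so Wirtinger's inequalities give
$\int G''^2\geq4\int G'^2$ and $\int G'^2\geq\int G^2$. Equivalently,
\[ \sum_{n\geq1}k_n^4|F_n|^2\geq16\sum_{n\geq1}k_n^2|F_n|^2,\qquad
   \sum_{n\geq1}k_n^2|F_n|^2\geq4\sum_{n\geq1}|F_n|^2. \]
Since $2|F'|^2+\frac{13}2|F|^2\geq-\sqrt{13}\,(|F|^2)'$ for any $F$, it follows
that
\begin{align*}
  \int_0^\infty\sum_{n\geq1}k_n^2e_n\dup t
  &\geq\sum_{n\geq1}k_n^2\int_0^\infty
  \Big(2|F_n'|^2+\frac{13}2|F_n|^2\Big)\dup t\\
  &\geq\sqrt{13}\sum_{n\geq1}k_n^2|F_n(0)|^2\geq4\sqrt{13}\,|F_1(0)|^2.
\end{align*}
As $4\sqrt{13}>12$, inequality~\eqref{eqn:outside} shows that $J\geq0$.
\end{proof}

\section{Lower Bound on the Spectral Gap}

\begin{theorem}\label{thm:gap}
Let $\Omega\subseteq\real^2$ be bounded, open and convex. Then
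\[ \mu_2-\mu_1\geq2\pi\lambda R^{-2}. \]
In particular $\mu_1$ is simple.
\end{theorem}

\begin{proof}
By lemma~\ref{thm:approx} we may assume that $\Omega$ is admissible. Choose
$w=c_1f_1+c_2f_2$ with $\|w\|_2=1$ and $w(0)=0$, and let $u=Tw$. Then
$\Delta^2w-\mu_1w=(\mu_2-\mu_1)c_2f_2$. Since $u\in W_0^{1,2}(\Omega)$,
theorem~\ref{thm:rellich} gives
\[ 4\lambda\|u\|_2^2\leq4\|\nabla u\|_2^2
   \leq-2(\mu_2-\mu_1)c_2\int uf_2\leq2(\mu_2-\mu_1)\|u\|_2. \]
By~\eqref{eqn:inj} we have $\|u\|_2\geq\pi R^{-2}$, and the result follows.
\end{proof}

\begin{note}
For the rectangle $[0,h]\times[0,1]$ we have $\lambda=\pi^2(1+h^{-2})$ and
$R^2=(1+h^2)/4$, so the theorem states that
\[ \mu_2-\mu_1\geq8\pi^3h^{-2}. \]
The order is correct as $h\rightarrow\infty$. Indeed if $c^4$ and $g_1$ are the
first eigenvalue and groundstate of the clamped beam on $[0,1]$, then
$\mu_1\geq c^4$, while test functions of the form $g(x_1/h)g_1(x_2)$ show that
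$\mu_2\leq c^4+O(h^{-2})$.
\end{note}

\section{The Groundstate}

\begin{theorem}\label{thm:pr}
Let $\Omega\subseteq\real^2$ be bounded, open and convex. Then
\[ \mu_1\Big(\int_\Omega f_1\Big)^2\geq8\pi\|\nabla f_1\|_2^2, \]
and equality holds if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
We shall find a vector field $U\in W_0^{2,2}(\Omega)$ with
$\|U\|_2^2\leq2R^2/\pi$ such that
\begin{equation}\label{eqn:deficit}
  4\|\nabla f_1\|_2^2+Q_\mu(U)\leq\frac{\mu_1}{2\pi}\Big(\int f_1\Big)^2,
  \qquad f_1=\dv U\text{ in }\Omega\setminus\overline D.
\end{equation}
Since $Q_\mu(U)\geq0$, this implies the inequality.

Suppose first that $\Omega$ is admissible. For each $N$ there is a non-zero
$w_N$ in the span of $f_1,\dots,f_N$ such that $u_N=Tw_N$ is orthogonal to
$f_2,\dots,f_N$, because this imposes only $N-1$ linear conditions.
By~\eqref{eqn:inj} we may normalise so that $\|u_N\|_2=1$. Let $U_N$ be the
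field $U$ associated with $w_N$. The function $\Delta^2w_N-\mu_1w_N$ lies in
the span of $f_2,\dots,f_N$, so it is orthogonal to $u_N$.
Theorems~\ref{thm:rellich} and~\ref{thm:field} (iv) now give
\[ 4\|\nabla u_N\|_2^2+Q_\mu(U_N)\leq\frac{\mu_1}{2\pi}\Big(\int u_N\Big)^2,
   \qquad\|U_N\|_2^2\leq2\|w_N\|_2\leq\frac{2R^2}\pi. \]
Thus $u_N$ is bounded in $W_0^{1,2}$ and $U_N$ is bounded in $W_0^{2,2}$. Along
a subsequence both converge weakly in these spaces and strongly in $L^2$. The
limit of $u_N$ has unit norm and is orthogonal to $f_n$ for all $n\geq2$, so
after a change of sign it is $f_1$. Since $u_N=\dv U_N$ outside $\overline D$,
lower semicontinuity gives~\eqref{eqn:deficit}.

For general $\Omega$ we apply this to the regions of lemma~\ref{thm:approx}.
The corresponding fields are bounded in $W^{2,2}$, and by
theorem~\ref{thm:gap} a subsequence of the groundstates converges to
$\pm f_1$. So~\eqref{eqn:deficit} passes to the limit.

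If equality holds in the theorem then $Q_\mu(U)=0$. By simplicity $U=f_1e$ for
a constant vector $e$, so $f_1=e\cdot\nabla f_1$ in
$\Omega\setminus\overline D$. If $\Omega\neq D$ this open set is not empty.
Since $f_1$ is real analytic the equation then holds throughout $\Omega$, and
we reach the contradiction
\[ 1=\int f_1^2=\int f_1\,e\cdot\nabla f_1=0. \]

Conversely let $\Omega=D$. Then $f_1$ is radial, and
$w=-\int_\rho^1sf_1(s)\dup s$ lies in $\mathcal D$. For this function $U=Z=0$
and $Tw=f_1$. Also $B=0$, because $x\cdot\Delta V=\Delta w-2f_1$ vanishes on
$\partial D$. The integral in~\eqref{eqn:rellich} is zero since $f_1$ is an
eigenfunction. So~\eqref{eqn:rellich} reduces to the required equality.
\end{proof}

From now on we choose the sign of $f_1$ so that $\int f_1>0$. This determines
$f_1$ uniquely, so it is invariant under every isometry of $\Omega$.

\begin{theorem}\label{thm:centre}
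Let $x_0$ be the centre of any largest disk in the bounded convex region
$\Omega$. Then $f_1(x_0)\geq(2\pi\lambda/\mu_1)^{1/2}R^{-2}$.
\end{theorem}

\begin{proof}
If $\Omega$ is admissible, theorem~\ref{thm:rellich} with $w=f_1$ and
inequality~\eqref{eqn:inj} give
\[ 2\pi\mu_1f_1(0)^2\geq4\lambda\|Tf_1\|_2^2\geq4\pi^2\lambda R^{-4}. \]
By lemma~\ref{thm:approx} the resulting bound on $|f_1(0)|$ holds for every
convex $\Omega$.

To find the sign, consider the convex regions $\Omega_s=(1-s)\Omega+sD$ for
$0\leq s\leq1$. The contact points of $D$ with $\partial\Omega$ lie on
$\partial\Omega_s$, so $D$ is a largest disk in each of them. By
lemma~\ref{thm:approx} and theorems~\ref{thm:gap} and~\ref{thm:pr}, the
normalised groundstate with positive mean depends continuously on $s$ in the
uniform norm. Its value at the origin never vanishes. It is positive when
$s=1$, because the groundstate of the disk has one sign~\cite{Bogg,GGS}.
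\end{proof}

\begin{note}
Theorem~\ref{thm:gap} makes the argument used in~\cite{Owen} to estimate the
negative part available for every convex region. Let $g\geq0$ have unit norm
and put $\gamma=\int gf_1$. If $\gamma\geq0$ then
$|f_1^-|\leq|f_1-\gamma g|$, and so
\[ \|f_1^-\|_2^2\leq1-\gamma^2\leq\frac{Q(g)-\mu_1}{\mu_2-\mu_1}
   \leq\frac{R^2(Q(g)-\mu_1)}{2\pi\lambda}. \]
We have not obtained a small bound on $\|f_1^-\|_2$ which is uniform over all
convex regions.
\end{note}

\section{Operators of Higher Order}

When the inscribed disk touches the boundary at opposite points there is a
shorter argument, which does not depend on the order of the operator.

\begin{theorem}\label{thm:poly}
Let $\Omega\subseteq\real^2$ be bounded, open, convex and centrally symmetric,
and let $m\geq1$ be an integer. Let $\mu$ be the first eigenvalue of
$(-\Delta)^m$ with form domain $W_0^{m,2}(\Omega)$. Then every real groundstate
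$f$ satisfies
\[ \mu\Big(\int_\Omega f\Big)^2
   \geq4\pi m\,\|(-\Delta)^{(m-1)/2}f\|_{L^2(\real^2)}^2. \]
Consequently $\mu$ is simple.
\end{theorem}

\begin{proof}
By symmetry we may assume that $D\subseteq\Omega\subseteq\real\times(-1,1)$.
Let $u\in C_c^\infty(\Omega)$ be real and put $r(x_2)=\int u\dup x_1$. Write
$r=r_0+r_1'$, where $r_0,r_1\in C_c^\infty(-1,1)$ are even. By Abel's inversion
formula there are radial functions $\phi,\psi\in C_c^\infty(D)$ with
$\int\phi\dup x_1=r_0$ and $\int\psi\dup x_1=r_1$. Then $z=\phi+\partial_2\psi$
is even in $x_1$, and $\int z\dup x_1=r$. Hence, by convexity,
\[ v=\int_{-\infty}^{x_1}(u-z)(s,x_2)\dup s,\qquad
   w=x_1v+\int_{-\infty}^{x_1}sz(s,x_2)\dup s \]
both lie in $C_c^\infty(\Omega)$.

Let $\hat u(\xi)=\int e^{-i\xi\cdot x}u$. Since $\partial_1v=u-z$ and
$\partial_1w=v+x_1u$,
\[ \hat v=\frac{\hat u-\hat z}{i\xi_1},\qquad
   \hat w=\frac{\partial_1\hat u}{\xi_1}-\frac{\hat u-\hat z}{\xi_1^2}, \]
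and therefore
\begin{equation}\label{eqn:fourier}
  2\re\overline{\hat u}\hat w+|\hat v|^2
  =\partial_1\Big(\frac{|\hat u|^2-|\hat z|^2}{\xi_1}\Big)
  +\frac{\partial_1|\hat z|^2}{\xi_1}.
\end{equation}
Both quotients on the right are Schwartz functions, because $\hat u=\hat z$
when $\xi_1=0$ and $\hat z$ is even in $\xi_1$.

Put $\tau=|\xi|^2$ and $b(\tau)=\tau^m-\mu$, and write $\hat\phi=\Phi(\tau)$
and $\hat\psi=\Psi(\tau)$. Then $|\hat z|^2=\Phi^2+\xi_2^2\Psi^2$. After an
integration by parts, the integral of $b$ times~\eqref{eqn:fourier} becomes
\begin{align*}
  &-2\int b'|\hat u|^2\dup\xi
  +2\int\big\{(b\Phi^2)'+\xi_2^2(b\Psi^2)'\big\}\dup\xi\\
  &\qquad=-2\int b'|\hat u|^2\dup\xi+2\pi\mu\Phi(0)^2-\int b\Psi^2\dup\xi,
\end{align*}
as one sees by using polar coordinates. If $Q_\mu$ now denotes the form of
$(-\Delta)^m-\mu$, this says that
\begin{equation}\label{eqn:poly}
  2Q_\mu(u,w)+Q_\mu(v)+Q_\mu(\psi)+2m\|(-\Delta)^{(m-1)/2}u\|_2^2
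  =\frac\mu{2\pi}\Big(\int u\Big)^2.
\end{equation}

We next show that $\|w\|_{W^{m,2}}\leq C\|u\|_{W^{m,2}}$. For functions $g$ of
one variable supported in a fixed interval we have
$\|g\|_{W^{j,2}}\leq C\|g''\|_{W^{j-2,2}}$. Applying this with $j=0$ and $j=m$
to the partial Fourier transform of $w$ in $x_2$ gives
\[ \|w\|_{W^{m,2}}^2\leq C\int(1+|\xi|^2)^m(1+\xi_1^2)^{-2}
   \big|\widehat{\partial_1^2w}\big|^2\dup\xi. \]
Here $\partial_1^2w=u+\partial_1(x_1u)-z$, and the first two terms contribute
at most $C\|u\|_{W^{m,2}}^2$. For the third we have
$|\hat z(\xi)|\leq|\hat r(|\xi|)|$, and the integral of $(1+\xi_1^2)^{-2}$ with
respect to arc length over a circle $|\xi|=\kappa$ is bounded independently of
$\kappa$. So its contribution is at most
$C\|r\|_{W^{m,2}}^2\leq C\|u\|_{W^{m,2}}^2$.

Now let $u\rightarrow f$ in $W_0^{m,2}(\Omega)$. Then
$Q_\mu(u,w)=Q_\mu(u-f,w)\rightarrow0$. Since $Q_\mu(v)$ and $Q_\mu(\psi)$ are
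non-negative, the inequality follows from~\eqref{eqn:poly}. A multiple
eigenvalue would have a groundstate of mean zero, which the inequality
excludes.
\end{proof}

\section{Appendix}

The following estimate was used in the proof of lemma~\ref{thm:J}. Norms here
are those of $L^2((0,1),\rho\dup\rho)$.

\begin{lemma}\label{thm:disk}
Let $0\leq\mu\leq320/3$, let $h(\rho)\zeta\in W^{2,2}(D)$ and put
$\tilde h=h(1)-\frac12h'(1)(1-\rho^2)$. Then
\[ \big(\|\Delta_1h\|^2-\mu\|h\|^2\big)
   -\big(\|\Delta_0\tilde h\|^2-\mu\|\tilde h\|^2\big)
   +2\re\overline{h(1)}h'(1)\geq-12|h(1)|^2. \]
\end{lemma}

\begin{proof}
By treating real and imaginary parts separately we may assume that $h$ is real.
Write $h(1)=b$ and $h'(1)=b+2c$. Put $h_0=b\rho-c\rho(1-\rho^2)$ and $e=h-h_0$,
so that $E=e(\rho)\zeta$ lies in $W_0^{2,2}(D)$.

The function $E^+=(\partial_1+i\partial_2)E$ lies in $W_0^{1,2}(D)$ and has
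angular dependence $\zeta^2$. Moreover $\|E^+\|_2=\|\nabla E\|_2$ and
$\|\nabla E^+\|_2=\|\Delta E\|_2$. The first positive zeros of the Bessel
functions $J_1$ and $J_2$ satisfy $j_{1,1}>3.8$ and $j_{2,1}>5.1$, so
\[ \|\Delta_1e\|^2\geq j_{2,1}^2j_{1,1}^2\|e\|^2\geq320\|e\|^2
   \geq3\mu\|e\|^2. \]
The function $\Delta(h_0\zeta)=8cx$ is harmonic, and hence orthogonal to
$\Delta E$. Using also $\|h\|^2\leq\frac32\|h_0\|^2+3\|e\|^2$, we obtain
\[ \|\Delta_1h\|^2-\mu\|h\|^2\geq16c^2-\tfrac32\mu\|h_0\|^2. \]
Direct integration gives $\|\Delta_0\tilde h\|^2=2(b+2c)^2$ and
\[ \|h_0\|^2=\frac{b^2}4-\frac{bc}6+\frac{c^2}{24},\qquad
   \|\tilde h\|^2=\frac{7b^2}{24}-\frac{bc}3+\frac{c^2}6. \]
The left hand side of the inequality in the lemma is therefore at least
\[ (8c^2-4bc)+\frac\mu{48}(5c^2-4bc-4b^2)
   \geq-\Big(\frac12+\frac\mu{10}\Big)b^2\geq-12b^2.\qedhere \]
\end{proof}

\end{document}
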